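\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathsf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{Local Decoding Against Deletions Needs $(\log n)^{\Omega(1)}$ Queries,\\ and $n^{o(1)}$ Non-Adaptive Queries Suffice}
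\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A locally decodable code (LDC) for deletions lets a receiver recover any one bit of an $n$-bit message from a few symbols of the codeword, after an adversary has deleted a constant fraction of it. Adaptive decoders can do this with $\mathrm{polylog}(n)$ queries. Gupta (STOC 2024) proved that a constant number of queries is never enough, however long the code is, and conjectured that non-adaptive decoders need $\Omega(n)$ queries.

We show that codes of any length need $\Omega((\log n)^{0.63})$ adaptive queries and $\Omega((\log n)^{1.7})$ non-adaptive queries. The adaptive query complexity is therefore $(\log n)^{\Theta(1)}$. We also disprove Gupta's conjecture, by constructing binary codes that tolerate a constant fraction of insertions and deletions and are decoded with $k=2^{O(\sqrt{\log n\log\log n})}$ non-adaptive queries. These codes have length at most $2^k$. We prove that every non-adaptive code of length $2^{\mathrm{poly}(k)}$ has $k\ge 2^{\Omega(\sqrt{\log n})}$, so in this range the construction is optimal up to a factor $O(\sqrt{\log\log n})$ in the exponent.
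\end{abstract}

\tableofcontents

\section{Introduction}

Codes for \emph{synchronization errors}, in which symbols are deleted or inserted, go back to Levenshtein~\cite{Lev66}. Such errors shift everything that follows them, so the receiver does not know which position of the codeword it is looking at. This is a particular problem for \emph{locally decodable codes}~\cite{KT00}, whose decoders read only a few positions.

Ostrovsky and Paskin-Cherniavsky~\cite{OP15} showed that local decoding is still possible in this setting. Their decoder, and the later one of Block et al.~\cite{BBGKZ20}, finds the symbols it wants by binary search and makes $\mathrm{polylog}(n)$ adaptive queries. In the other direction, Blocki et al.~\cite{BCGLZZ21} proved exponential length lower bounds for a constant number of queries. Gupta~\cite{Gup24} then proved that constant query deletion LDCs do not exist at any length.

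This leaves two questions. First, how fast must the number of queries grow with $n$? Gupta's theorem gives no explicit rate. Second, is adaptive search necessary? Gupta conjectured that it is, in the strongest sense: a non-adaptive decoder should need $\Omega(n)$ queries, which is enough to recover the entire message~\cite[Conjecture 1.2]{Gup24}.

In this work, we answer the first question up to a constant in the exponent and show that the conjecture is false.

\subsection{Our Results}

Throughout, $k$ is the number of queries, $\eps$ is the fraction of deletions, and $\frac12+\gamma$ is the success probability (see Definition~\ref{def:ldc}). We write $\alpha:=\log_2\frac32$. Our first result is a lower bound that does not depend on the length of the code.

\begin{theorem}\label{thm:lower}
Fix $\eps,\gamma>0$ and an alphabet $\Sigma$. For every $M$, every $(k,\eps,\gamma)$ deletion LDC $\C:\{0,1\}^n\to\Sigma^M$ has
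\[
k=\Omega\big((\log n)^{\log_3 2}\big),\qquad\text{where }\log_32>0.63 .
\]
If the decoder is non-adaptive, then $k=\Omega\big((\log n/\log\log n)^{1/\alpha}\big)$, where $1/\alpha>1.7$.
\end{theorem}

Together with~\cite{OP15,BBGKZ20}, this shows that for small constant $\eps$ the optimal number of adaptive queries is $(\log n)^{\Theta(1)}$. Our second result disproves Gupta's conjecture.

\begin{theorem}\label{thm:upper}
Let $\eps_0=10^{-6}$. For all integers $d\ge2$ and $s\ge1$ there is a code $\C:\{0,1\}^n\to\{0,1\}^M$ with
\[
n=s\cdot d^{d^2},\qquad k\le s\cdot d^{O(d)},\qquad M\le s\cdot 2^{d^{O(d)}},
\]
whose non-adaptive $k$-query decoder recovers any message bit with probability at least $\frac23$ after any $\eps_0M$ insertions and deletions. In particular, for every large $n$ there is such a code with
\[
k=2^{O(\sqrt{\log n\log\log n})}\qquad\text{and}\qquad M\le 2^k .
\]
\end{theorem}

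The conjecture also fails for short codes. Taking $d$ to be a large constant gives codes of constant rate with $k/n$ as small as we like. Letting $d$ grow slowly gives $M=n^{1+o(1)}$ and $k=n/(\log n)^{\omega(1)}$.

Our third result shows that $\sqrt{\log n}$ is the right exponent, unless writing down a single query position takes far more bits than the decoder reads.

\begin{theorem}\label{thm:tight}
Fix $\eps,\gamma>0$ and $\Sigma$. Every non-adaptive $(k,\eps,\gamma)$ deletion LDC $\C:\{0,1\}^n\to\Sigma^M$ has
\[
k+\log M\ \ge\ 2^{\Omega(\sqrt{\log n})}.
\]
Moreover, there is an absolute constant $c'>0$ such that adaptive decoders need $k=\Omega(\log n/\log\log n)$ whenever $\log M\le n^{c'/\log\log n}$.
\end{theorem}

Thus the least possible value of $k+\log M$ for non-adaptive codes is $2^{\widetilde\Theta(\sqrt{\log n})}$. The lower bounds carry over to locally correctable codes (LCCs).

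\begin{corollary}\label{cor:lcc}
Theorems~\ref{thm:lower} and~\ref{thm:tight} also hold for deletion LCCs.
\end{corollary}

Two gaps remain. We do not determine the exponent of $\log n$ for adaptive decoders. For non-adaptive codes of unrestricted length, we only place the answer between $(\log n)^{1.7}$ and $2^{\widetilde O(\sqrt{\log n})}$. We expect that very long codes do not help, but we have not been able to prove this.

\begin{conjecture}
Fix $\eps,\gamma>0$ and $\Sigma$. Every non-adaptive $(k,\eps,\gamma)$ deletion LDC, of any length, has $k\ge2^{\Omega(\sqrt{\log n})}$.
\end{conjecture}

\subsection{Related Works}

\paragraph{Lower bounds for deletion LDCs.}
Blocki et al.~\cite{BCGLZZ21} introduced random deletions at many scales as a hard error distribution. For constant $k\ge4$ they proved $n=O((\log M)^{2k-4})$, and they showed that codes of polynomial length need $k=\Omega(\log n/\log\log n)$. Our Theorem~\ref{thm:quant} lowers the exponent of $\log M$ to $O(\log k)$.

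The closest work to ours is Gupta's~\cite{Gup24}. It shows by an energy increment argument that only boundedly many scales are significant, places deletions at those scales, and compresses the answers to all queries into a short string. We follow this plan, but use none of its lemmas. Our gain comes from a recursion of depth $\log k$ in place of $k$, from measuring progress by entropy, and from a more economical deletion pattern.

\paragraph{Constructions.}
The compilers of~\cite{OP15,BBGKZ20} turn an LDC for substitutions into an adaptive LDC for insertions and deletions. As in those works, which build on~\cite{SZ99}, we label each block with its index and protect it with an inner code. Relaxed and amortized versions of the problem are studied in~\cite{BBCGLZZ23,BZ25}. We know of no earlier non-adaptive construction with $o(n)$ queries in the standard model.

\paragraph{Tools from elsewhere.}
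Our outer code is a tensor power of a Reed--Muller code, decoded by finite differences as in~\cite{Ree54}. Lemma~\ref{lem:diff} is a simple case of the principle that Lipschitz functions are nearly affine at most scales~\cite{BJLPS99}. The lower bound uses heavy paths~\cite{ST83} and entropy increments in the style of~\cite{Tao06}, with tests that receive side information as in~\cite{JP14}. Its last step, and the reduction from adaptive to non-adaptive decoders, are due to Katz and Trevisan~\cite{KT00}.

\section{Technical Overview}

This section is informal. Both parts of the paper rest on one tradeoff. An adversary who wants to disturb distances at $L$ different scales can afford a relative disturbance of about $1/\sqrt L$ at each scale, and no more.

\subsection{The Lower Bound}

Split the received word recursively into blocks. A set of queries then forms a tree. Our adversary shifts each block by an independent random amount, so the true positions of the queries follow a branching random walk.

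Follow the heavy path of the query tree. Each subtree that hangs off it contains at most half of the queries. Suppose we have a \emph{sketch} of $H$ bits, taken at a random location, that predicts the answers of all these smaller subtrees. Call a layer \emph{significant} if shifting at that scale changes the answers to some query tree. Each significant layer uses up some of the entropy of the sketch, so there are only about $H$ of them.

The adversary can thus afford relative shifts of about $1/\sqrt H$ at every significant layer. After that, only about $\sqrt H$ offsets can be told apart at each layer. A second entropy argument shows that about $H\cdot\sqrt H$ bits suffice to predict the answers to trees with twice as many queries, at all layers and offsets. After $\log k$ doublings we have a sketch of $\exp(\widetilde O(k^\alpha))$ bits that predicts every message bit, so $n$ is at most this large.

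There are also at most $\log M$ layers in total. With this count, each doubling costs only a factor $\mathrm{poly}(k,\log M)$, which gives $n\le(k\log M)^{O(\log k)}$.

\subsection{The Construction}

The encoder writes a copy of an outer code at each of $L$ widely separated scales, and the decoder picks one scale at random. At most scales, the map from received positions to codeword positions is affine up to a relative error $1/N$, where $N$ is a small power of $L$. Its slope is unknown, so the decoder tries all $O(N)$ possibilities in parallel.

It remains to design an outer code that can be decoded when distances are known only up to a factor $1\pm1/N$. This precision is enough to follow an arithmetic progression through $O(\log N)$ consecutive bits of the position, while losing control of the lower ones. We put a Reed--Muller code on each of $d$ consecutive groups of digits and take the tensor product. Each factor multiplies the message length by $N^{\Omega(1)}$ and the number of queries by only $\mathrm{polylog}(N)$. The slope is common to all the factors, so we pay for guessing it only once. This gives $n=N^{\Omega(d)}$ and $k=\mathrm{poly}(N)\cdot(\log N)^{O(d)}$, and we choose $N=d^{\Theta(d)}$.

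\section{Preliminaries}

\subsection{Model Definitions}

\begin{definition}[Deletion LDC]\label{def:ldc}
Let $\eps,\gamma\in(0,\frac12]$. A map $\C:\{0,1\}^n\to\Sigma^M$ is a \emph{$(k,\eps,\gamma)$ deletion LDC} if for every $i\in[n]$ there is a randomized decoder with the following property. For every $x$, and every $y$ obtained from $\C(x)$ by at most $\eps M$ deletions, the decoder reads at most $k$ symbols of $y$ and outputs $x[i]$ with probability at least $\frac12+\gamma$. The decoder is given $|y|$, and queries out of range return a fixed symbol. It is \emph{non-adaptive} if its queries do not depend on the symbols it reads.
\end{definition}

The definition in~\cite{Gup24} has $\gamma=\eps$ and messages in $\Sigma^n$. Restricting to binary messages only strengthens our lower bounds.

\begin{definition}[Deletion LCC]
A \emph{$(k,\eps,\gamma)$ deletion LCC} is an injective map $\C:\{0,1\}^n\to\Sigma^M$ with such a decoder for every codeword symbol $\C(x)[p]$.
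\end{definition}

\subsection{Notation}

\begin{itemize}
\item Logarithms are in base $2$. Codewords and received words are indexed from $0$.
\item We write $a\pm b$ for a number in $[a-b,a+b]$. Edit distance counts insertions and deletions.
\item $\Ent$ is Shannon entropy and $\TV$ is total variation distance. We use Pinsker's inequality in the form $\TV(\mu,\nu)^2\le D_{\mathrm{KL}}(\mu\|\nu)$.
\item Sections~\ref{sec:lower} and~\ref{sec:upper} are independent, and each has its own parameters.
\end{itemize}

\section{Lower Bounds for \textit{k}-Query Deletion LDCs}\label{sec:lower}

All of our lower bounds follow from the next theorem.

\begin{theorem}\label{thm:quant}
There is an absolute constant $c$ with the following property. Let $\C:\{0,1\}^n\to\Sigma^M$ be a non-adaptive $(k,\eps,\gamma)$ deletion LDC, and let $Q:=k\log(2|\Sigma|)/(\eps\gamma)$. Then
\[
n\le Q^{ck^{\alpha}}\qquad\text{and}\qquad n\le\big(Q\log(2M)\big)^{c\log(k+1)}.
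\]
\end{theorem}

Fix such a code and let $K:=k+1$. Since $\C$ is injective, $n\le M\log|\Sigma|$, so we may assume that $M\ge100K/\eps$.

\subsection{Definitions and Useful Lemmas}

\subsubsection{Parameters}

Let $J:=\lfloor\log K\rfloor$, $\Gamma:=\Sigma\times\{0,1\}$ and $h:=\lceil\log|\Gamma|\rceil$. Set
\[
\delta_j:=\frac{\eps\gamma}{8}\cdot128^{\,j-J}\quad(0\le j\le J),\qquad R:=\big\lceil100K^4h/\delta_0^3\big\rceil .
\]
Note that $R\le Q^{O(1)}$. Let $m$ be the least integer with $R^{m-1}\ge M$. Define
\begin{equation}\label{eq:params}
H_0:=h,\qquad L_j:=\min\{m,RH_j\},\qquad \eta_j:=R^{-3}L_j^{-1/2},\qquad H_{j+1}:=R^2H_j/\eta_j .
\end{equation}
The sequence $\eta_j$ is non-increasing. An \emph{$\ell$-block} is an interval $[aR^\ell,(a+1)R^\ell)$ with $a\ge0$ an integer. Its \emph{children} are the $R$ many $(\ell-1)$-blocks inside it.

Let $\Omega:=\{0,1\}^n\times\Z_M$, with the uniform distribution and the shift $S(x,p):=(x,p+1)$. Let $M_0:=\lfloor\eps M/2\rfloor$, and define $z:\Omega\to\Gamma$ by
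\[
z(x,p):=\big(\C(x)[p],\ \one[0\le p<M_0]\big).
\]
We call the second coordinate the \emph{marker}. It is used only in Section~\ref{sec:conclude}.

\subsubsection{Comparing Distributions of Answers}

Let $X$ be a random vector in $\mathbb{R}^{\Gamma^r}$ on a finite probability space, where $r\le K$. We call $r$ its \emph{size}, and define
\[
\|X\|:=\max_{\psi:\,\Gamma^r\times\Gamma^{K-r}\to[0,1]}\ \E\Big[\max_{b\in\Gamma^{K-r}}\big|\langle X,\psi(\cdot,b)\rangle\big|\Big].
\]
One should think of $b$ as the answers to the other queries, which may help in choosing the test. This is a seminorm that depends only on the law of $X$. It is unchanged by permuting the $r$ coordinates, and by Jensen's inequality it does not increase under conditional expectation. A \emph{random distribution} is a random vector whose values are probability distributions.

\begin{lemma}\label{lem:norm}
\begin{enumerate}[label=(\alph*)]
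\item For random distributions $X,X'$ and any $\psi:\Gamma^r\to[0,1]$, we have $\E|\langle X-X',\psi\rangle|\le\|X-X'\|\le\E\,\TV(X,X')$.
\item For random distributions of total size at most $K$, we have $\|\bigotimes_cX_c-\bigotimes_cX_c'\|\le\sum_c\|X_c-X_c'\|$.
\item Let $\cB$ be a $\sigma$-algebra and $D:=X-\E[X\mid\cB]$. There is a function $W$ of $D$ with at most $2^{Kh+1}$ values such that $\|\E[X\mid\cB,W]-\E[X\mid\cB]\|\ge\|D\|$.
\item If $\cB\subseteq\cB'$, and the random distribution $\phi(Y)$ is a function of a random variable $Y$, then
\[
\big\|\E[\phi(Y)\mid\cB']-\E[\phi(Y)\mid\cB]\big\|^2\le\Ent(Y\mid\cB)-\Ent(Y\mid\cB').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate. For (b), change one factor at a time. If $U$ is the product of the other factors, then $|\langle(X-X')\otimes U,\psi(\cdot,\cdot,b)\rangle|\le\max_{a}|\langle X-X',\psi(\cdot,a,b)\rangle|$, and the pair $(a,b)$ ranges over $\Gamma^{K-r}$, where $r$ is the size of $X$.

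For (c), let $\psi$ attain $\|D\|$, and let $W=(b,\sigma)$ consist of a maximizing $b$ and the sign $\sigma\in\{-1,1\}$ of $\langle D,\psi(\cdot,b)\rangle$. Then
\[
\|\E[D\mid\cB,W]\|\ge\E\big[\sigma\langle\E[D\mid\cB,W],\psi(\cdot,b)\rangle\big]=\E\big[\sigma\langle D,\psi(\cdot,b)\rangle\big]=\|D\|.
\]

For (d), part (a) bounds the norm by the expected total variation distance between the laws of $Y$ given $\cB'$ and given $\cB$. Now apply the Cauchy--Schwarz and Pinsker inequalities.
\end{proof}

\subsubsection{Kernels and Significant Layers}

A \emph{kernel} of size $r\le K$ is a map $f$ from $\Omega$ to distributions on $\Gamma^r$. Its \emph{order} is $\lfloor\log r\rfloor$. Write $S^tf:=f\circ S^t$ and $A_vf:=\frac1v\sum_{u=0}^{v-1}S^uf$. At every point of $\Omega$,
\begin{equation}\label{eq:smooth}
\TV(S^tA_vf,\,A_vf)\le|t|/v .
\end{equation}
For $\omega$ uniform in $\Omega$ and an independent $U$ uniform in $\{0,\ldots,v-1\}$, let
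\[
\osc_v(g):=\|g(S^U\omega)-(A_vg)(\omega)\|.
\]

We now choose the width $w_\ell$ of the random shifts at each layer $\ell$. At the same time we build a family $\cF_\ell$ of kernels that describe query trees of height $\ell$.

\begin{definition}[Significant layers]\label{def:layers}
The family $\cF_0$ contains one kernel, which maps $\omega$ to the point mass at $z(\omega)$. For $\ell=1,\ldots,m$ in turn, do the following.
\begin{enumerate}
\item Let $\cP_\ell$ consist of all kernels $f_1\otimes S^{t_2}f_2\otimes\cdots\otimes S^{t_\nu}f_\nu$ of size at most $K$, where $\nu\ge1$, all $f_c\in\cF_{\ell-1}$, all $|t_c|\le3R^\ell$, and no factor has larger size than $f_1$.
\item Let $v_{j,\ell}:=\lceil\eta_jR^\ell\rceil$. Find the least $j$ such that some $g\in\cP_\ell$ of order $j$ has $\osc_{v_{j,\ell}}(g)>\delta_j$. If there is one, call layer $\ell$ \emph{significant of type $j$} and set $w_\ell:=v_{j,\ell}$. Otherwise set $w_\ell:=1$.
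\item Let $\cF_\ell:=\{A_{w_\ell}g:g\in\cP_\ell\}$.
\end{enumerate}
\end{definition}

The point of this rule is that small offsets never matter.

\begin{lemma}\label{lem:stable}
If $f\in\cF_\ell$ has order $j$ and $|t|\le\delta_j\eta_jR^\ell$, then $\|S^tf-f\|\le3\delta_j$.
\end{lemma}

\begin{proof}
If $\ell=0$ then $t=0$. Otherwise write $f=A_{w_\ell}g$ and $v:=v_{j,\ell}$. If layer $\ell$ has type at most $j$, then $w_\ell\ge v$ and \eqref{eq:smooth} applies.

If not, then $\osc_v(g)\le\delta_j$. Substituting $S^{-U}\omega$ for $\omega$ and averaging over $U$ gives $\|g-\tilde g\|\le\delta_j$, where $\tilde g:=A_v(\E_US^{-U}g)$. Applying \eqref{eq:smooth} to $\tilde g$, we get $\|S^tg-g\|\le2\delta_j+|t|/v\le3\delta_j$. The kernel $f$ is an average of shifts of $g$, so it satisfies the same bound.
\end{proof}

\subsection{Main Lemma}

The widths $w_1,\ldots,w_m$ are now fixed. Consider the random walk in which $\omega_m$ is uniform in $\Omega$ and $\omega_{\ell-1}:=S^{u_\ell}\omega_\ell$, where the $u_\ell$ are independent and uniform in $\{0,\ldots,w_\ell-1\}$. Each $\omega_\ell$ is uniform. Let $\cG_\ell$ be the $\sigma$-algebra generated by $\omega_m,u_m,\ldots,u_{\ell+1}$, so that $\cG_m\subseteq\cdots\subseteq\cG_0$.

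For a random variable $Y$ on this space, let $Y^t$ be the result of replacing $\omega_m$ by $S^t\omega_m$. This substitution preserves the measure and each $\cG_\ell$.

\begin{definition}[Sketch]
A \emph{$j$-sketch} is a random variable $Y$ on the space of the walk, with at most $2^{H_j}$ values, that determines $z(\omega_0)$ and has the following property. For every $\ell<m$, every $f\in\cF_\ell$ of order $i<j$, and every $|t|\le3R^{\ell+1}$, there is a random distribution $\phi(Y)$ with $\|f(S^t\omega_\ell)-\phi(Y)\|\le8\delta_i$.
\end{definition}

\begin{lemma}[Main lemma]\label{lem:main}
For every $0\le j\le J$, a $j$-sketch exists and at most $L_j$ layers have type $j$.
\end{lemma}

The variable $z(\omega_0)$ is a $0$-sketch, so this follows by induction from Lemmas~\ref{lem:count} and~\ref{lem:extend} below. Both use the following consequence of the heavy path decomposition.

\begin{lemma}\label{lem:unroll}
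Let $Y$ be a $j$-sketch, let $g\in\cP_\ell$ have order $j$, and let $f:=A_{w_\ell}g$. There is a random distribution $\phi(Y)$ with
\[
\|g(\omega_{\ell-1})-\E[\phi(Y)\mid\cG_{\ell-1}]\|\le\delta_j/4\qquad\text{and}\qquad\|f(\omega_\ell)-\E[\phi(Y)\mid\cG_\ell]\|\le\delta_j/4 .
\]
The second bound also holds for $j=\ell=0$ and $f\in\cF_0$.
\end{lemma}

\begin{proof}
The last claim holds because $Y$ determines $z(\omega_0)$. For the rest, expand the first factor of $g$ using Definition~\ref{def:layers}, then the first factor of that, and so on down to layer $0$. This gives $g(\omega_{\ell-1})=\E[Z\mid\cG_{\ell-1}]$ and $f(\omega_\ell)=\E[Z\mid\cG_\ell]$, where
\[
Z=(\text{point mass at }z(\omega_0))\otimes\bigotimes_cf_c(S^{t_c}\omega_{\ell_c}),\qquad f_c\in\cF_{\ell_c},\quad\ell_c<\ell,\quad|t_c|\le3R^{\ell_c+1}.
\]
Each $f_c$ was a factor other than the first in a product of size less than $2^{j+1}$. Hence its size is less than $2^j$, and its order $i_c$ is less than $j$. Also $\sum_c2^{i_c}<2^{j+1}$.

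Replace each factor of $Z$ by its approximation from $Y$, and call the result $\phi(Y)$. Since $\delta_i\le\frac{\delta_j}{128}2^{i-j+1}$ for $i<j$, Lemma~\ref{lem:norm}(b) gives $\|Z-\phi(Y)\|\le\sum_c8\delta_{i_c}\le\delta_j/4$. Now take conditional expectations.
\end{proof}

\begin{lemma}\label{lem:count}
If a $j$-sketch $Y$ exists, then at most $L_j$ layers have type $j$.
\end{lemma}

\begin{proof}
Suppose layer $\ell$ has type $j$. Then some $g\in\cP_\ell$ of order $j$ has $\|g(\omega_{\ell-1})-(A_{w_\ell}g)(\omega_\ell)\|>\delta_j$. By Lemma~\ref{lem:unroll}, $\|\E[\phi(Y)\mid\cG_{\ell-1}]-\E[\phi(Y)\mid\cG_\ell]\|>\delta_j/2$. By Lemma~\ref{lem:norm}(d),
\[
\Ent(Y\mid\cG_\ell)-\Ent(Y\mid\cG_{\ell-1})>\delta_j^2/4 .
\]
Over all layers, these differences are nonnegative and sum to at most $H_j$. So at most $4H_j/\delta_j^2\le RH_j$ layers have type $j$. There are only $m$ layers in total.
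\end{proof}

\begin{lemma}\label{lem:extend}
If $j<J$ and a $j$-sketch $Y$ exists, then a $(j+1)$-sketch exists.
\end{lemma}

\begin{proof}
We must also predict the kernels of order $j$. Write $\delta:=\delta_j$ and $\eta:=\eta_j$. In this proof, a block is an $\ell$-block inside $[0,R^{m+1})$ with $0\le\ell<m$, viewed as a set of integer offsets.

\paragraph{Greedy refinement.}
Working from the top down, we give each $\ell$-block $I$ a $\sigma$-algebra $\cB_I\subseteq\cG_\ell$. Start with $\cB$ equal to the $\sigma$-algebra of the parent of $I$, or the trivial one if $\ell=m-1$. Suppose there are $t\in I$ and $f\in\cF_\ell$ of order $j$ such that $X:=f(S^t\omega_\ell)$ satisfies
\[
\|X-\E[X\mid\cB]\|>8\delta .
\]
Then adjoin to $\cB$ the variable $W$ of Lemma~\ref{lem:norm}(c), which is $\cG_\ell$-measurable, and repeat. When no such pair remains, set $\cB_I:=\cB$. Let $s_I$ be the number of steps taken at $I$.

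\paragraph{Counting the steps.}
Consider one step, from $\cB$ to $\cB'$. We have $\|\E[X\mid\cB']-\E[X\mid\cB]\|>8\delta$. Let $\phi$ be given by Lemma~\ref{lem:unroll} for $f$. At least $\delta\eta|I|$ offsets $t'\in I$ satisfy $|t'-t|\le\delta\eta R^\ell$. For each of them, Lemmas~\ref{lem:stable} and~\ref{lem:unroll} give
\[
\|X-\E[\phi(Y^{t'})\mid\cG_\ell]\|\le3\delta+\delta/4 .
\]
Since $\cB\subseteq\cB'\subseteq\cG_\ell$, it follows that
\[
\|\E[\phi(Y^{t'})\mid\cB']-\E[\phi(Y^{t'})\mid\cB]\|\ge8\delta-2(3\delta+\delta/4)\ge\delta .
\]
By Lemma~\ref{lem:norm}(d), the step lowers $\Ent(Y^{t'}\mid\cB)$ by at least $\delta^2$. So it lowers $\sum_{t'\in I}\Ent(Y^{t'}\mid\cB)$ by at least $\delta^3\eta|I|$.

For a fixed $t'$, the entropy $\Ent(Y^{t'}\mid\cB)$ starts at no more than $H_j$ and never increases as we descend through the blocks containing $t'$. Hence the process stops, and
\begin{equation}\label{eq:steps}
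\sum_Is_I|I|\le\frac{H_jR^{m+1}}{\delta^3\eta}.
\end{equation}

\paragraph{Choosing an origin.}
Say that an $\ell$-block $I$ is \emph{near} $t_0$ if it contains a point within $3R^{\ell+1}$ of $t_0$. Each $I$ is near at most $7R|I|$ integers. At least $R^{m+1}/2$ integers lie in $[3R^m,R^{m+1}-3R^m)$. By \eqref{eq:steps}, one of them, $t_0$, satisfies
\[
\sum_{I\text{ near }t_0}s_I\le\frac{14RH_j}{\delta^3\eta}.
\]
Let $V$ be the tuple of all variables adjoined at blocks near $t_0$. The parent of a near block is near, so $V$ determines $\cB_I$ for every near $I$.

Now let $\ell<m$, let $f\in\cF_\ell$ have order $j$, and let $|t|\le3R^{\ell+1}$. The offset $t_0+t$ lies in a near $\ell$-block $I$. So $f(S^{t_0+t}\omega_\ell)$ is within $8\delta$ of its conditional expectation given $\cB_I$, which is a random distribution determined by $V$. Shifting by $-t_0$ shows that $(Y,V^{-t_0})$ has the property required of a $(j+1)$-sketch. The number of bits it takes is at most
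\[
H_j+(Kh+1)\frac{14RH_j}{\delta^3\eta}\le\frac{29Kh}{\delta_0^3}\cdot\frac{RH_j}{\eta}\le H_{j+1}.\qedhere
\]
\end{proof}

\subsection{The Deletion Pattern}

We want to shift each $\ell$-block of the received word by a random amount less than $w_\ell$. Doing this directly would cost a fraction $\sum_jL_j\eta_j$ of the symbols, which is too much. Instead we delete at a steady background rate, raise the rate at the start of each block, and lower it at the end. These changes of rate form a martingale, so only $\sum_jL_j\eta_j^2$ has to be small.

For each $\ell$-block $B\subseteq[0,2R^m)$ with $1\le\ell\le m$, let $\Theta_B:\mathbb{R}\to[0,1]$ be the following continuous function. It vanishes outside $B$, rises linearly from $0$ to $1$ on the first child of $B$, equals $1$ on the middle children, and falls linearly to $0$ on the last child. Choose independent \emph{heights} $u_B$ uniformly from $\{0,\ldots,w_\ell-1\}$, and let $G:=\sum_Bu_B\Theta_B$.

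For an integer $t$, let $\xi_\ell(t)$ be the slope on $[t,t+1]$ of $u_B\Theta_B$, where $B$ is the $\ell$-block containing $t$. The function $\xi_\ell$ is constant on $(\ell-1)$-blocks and has mean zero on $\ell$-blocks. It vanishes if layer $\ell$ is not significant, and $|\xi_\ell|\le R\eta_j\le R^{-2}$ if the layer has type $j$.

Call an $\ell$-block \emph{dead} if $|\xi_m+\cdots+\xi_{\ell'+1}|>1/R$ on it for some $\ell'\ge\ell$. Children of dead blocks are dead. Let $G^*$ be the sum of $u_B\Theta_B$ over the blocks that are not dead. Its slope is everywhere at most $1/R+1/R^2\le2/R$ in absolute value.

\begin{definition}[The deletion pattern]
Choose $s\in\{0,\ldots,R^m-1\}$ and $P\in\{0,\ldots,M_0-1\}$ uniformly and independently. Let $M':=\lfloor(1-\eps)M\rfloor+1$. The received word is $y[t]:=\C(x)[\pi(t)]$ for $0\le t<M'$, where
\[
\pi(t):=P+\big\lfloor(1+2/R)t+G^*(s+t)\big\rfloor-\lfloor G^*(s)\rfloor .
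\]
\end{definition}

The expression inside the first floor has slope between $1$ and $1+4/R$. Hence $\pi$ is strictly increasing, $\pi(0)=P$, and $\pi(t)\le P+(1+4/R)t+1<M$. So $y$ is always obtained from $\C(x)$ by fewer than $\eps M$ deletions.

The \emph{cyclic experiment} is the same, except that $P$ is uniform in $\Z_M$ and position $t$ is answered by $z(x,\pi(t)\bmod M)$. We next show that the kernels in $\cF_m$ describe it.

\begin{lemma}\label{lem:simulate}
Let $T\subseteq\{0,\ldots,M'-1\}$ with $|T|=K$. There is a random kernel $f\in\cF_m$ of size $K$, with a matching of its coordinates to $T$, whose law does not depend on $x$ and which has the following property. For every $x$, the law of the answers to $T$ in the cyclic experiment is within total variation distance $8K^4/R$ of $\E_f\,\E_{p\in\Z_M}f(x,p)$.
\end{lemma}

\begin{proof}
For distinct $t,t'\in T$, let $\ell(t,t'):=\lfloor\log_R|t-t'|\rfloor\le m-2$. Let $\Lambda$ consist of $m$ and all the numbers $\ell(t,t')$ and $\ell(t,t')+1$, so $|\Lambda|\le K^2$. Call a layer \emph{critical} if, for some $\lambda\in\Lambda$ and some $j$, it is the highest layer of type $j$ that is at most $\lambda$. There are at most $K^3$ critical layers.

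\paragraph{Two likely events.}
Let $E_1$ be the event that
\begin{itemize}
\item each pair $s+t,\ s+t'$ lies in a common $(\ell(t,t')+2)$-block, and
\item for each critical $\ell$, no point of $s+T$ lies in the first or last child of its $\ell$-block.
\end{itemize}
This event depends only on $s$, and fails with probability at most $K^2/R+2K^4/R$.

Let $E_2$ be the event that no point of $s+T$ lies in a dead block. For fixed heights and a uniform integer in an $m$-block, the partial sums $\xi_m+\cdots+\xi_\ell$ form a martingale. By Lemma~\ref{lem:main}, its variance is at most $\sum_jL_jR^2\eta_j^2=(J+1)R^{-4}\le R^{-3}$. By Doob's maximal inequality, it leaves $[-1/R,1/R]$ with probability at most $1/R$. Each $s+t$ is uniform modulo $R^m$, and the heights have the same law in both $m$-blocks. So $E_2$ fails with probability at most $K/R$, and $E_1\cap E_2$ fails with probability at most $4K^4/R$.

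\paragraph{Fixing the other layers.}
Let $G^\circ$ be the part of $G$ that comes from non-critical layers. For $t\in T$ put
\[
c(t):=\big\lfloor(1+2/R)t+G^\circ(s+t)\big\rfloor,\qquad e(t):=c(t)+\sum_{B\ni s+t,\ B\text{ at a critical layer}}u_B .
\]
On $E_1\cap E_2$ we have $\pi(t)-\pi(t')=e(t)-e(t')$ for all $t,t'\in T$. On the same event,
\begin{equation}\label{eq:offsets}
|c(t)-c(t')|\le3R^\ell\quad\text{whenever $\ell\ge1$ and $s+t,\ s+t'$ lie in a common $\ell$-block.}
\end{equation}
Indeed, $|\pi(t)-\pi(t')|\le2R^\ell$, and the two sums of heights differ by at most $\sum_{\ell'<\ell}(w_{\ell'}-1)\le R^\ell$.

Whether $E_1$ and \eqref{eq:offsets} hold depends only on $s$ and the non-critical heights. Condition on these data. If $E_1$ or \eqref{eq:offsets} fails, choose $f$ arbitrarily. Assume from now on that both hold. The critical heights are still independent and uniform.

\paragraph{Restoring the other layers.}
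Let $u'_B:=u_B$ at critical layers, let $u'_B$ be a fresh uniform height at all other layers, and put
\[
e'(t):=c(t)+\sum_{B\ni s+t}u'_B .
\]
We claim that the laws of $e$ and $e'$ are within total variation distance $4K^2/R$.

Group the blocks that meet $s+T$ according to which points they contain. These subsets form a laminar family, so there are at most $2K$ groups, and each group is a chain of blocks at consecutive layers. Both $e$ and $e'$ depend on the remaining randomness only through the total height of each chain.

The top layer $\ell$ of a chain lies in $\Lambda$. This is clear if $\ell=m$. Otherwise some $s+t,\ s+t'$ share an $(\ell+1)$-block but not an $\ell$-block, and $E_1$ gives $\ell(t,t')\le\ell\le\ell(t,t')+1$. Hence, if a chain has a layer of type $j$, then its highest such layer $\ell^*$ is critical. The fresh heights of type $j$ in the chain add up to at most $\sum_{\ell<\ell^*}\eta_jR^\ell\le2w_{\ell^*}/R$. Adding them to the uniform height at layer $\ell^*$ changes its law by at most $2/R$. Summing over at most $2K$ chains and $K$ types proves the claim.

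\paragraph{Identifying the kernel.}
Give each block $B$ that meets $s+T$ an \emph{anchor} $t_B\in T$. For a $0$-block it is the unique $t$ with $s+t\in B$. For any other block it is the anchor of a child containing the most points. Let $f_B(x,p)$ be the joint law of
\[
z\Big(x,\ p+c(t)-c(t_B)+\sum_{s+t\in B'\subseteq B}u'_{B'}\Big)\qquad(t\in T,\ s+t\in B).
\]
If $B$ is a $0$-block then $f_B\in\cF_0$. If $B$ is an $\ell$-block with $\ell\ge1$, then up to the order of the coordinates
\[
f_B=A_{w_\ell}\Big(\bigotimes_{B'}S^{\,c(t_{B'})-c(t_B)}f_{B'}\Big),
\]
where $B'$ runs over the children that meet $s+T$. By \eqref{eq:offsets} and induction, $f_B\in\cF_\ell$.

By $E_1$, a single $m$-block contains $s+T$. Let $f$ be its kernel. Then $\E_pf(x,p)$ is the law of the answers at the positions $e'(t)$ after a uniform shift in $\Z_M$. On $E_1\cap E_2$, the cyclic experiment answers at the positions $e(t)$ after a uniform shift. The total error is at most $4K^4/R+4K^2/R\le8K^4/R$.
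\end{proof}

\subsection{Concluding Theorems~\ref{thm:lower} and~\ref{thm:tight} and Corollary~\ref{cor:lcc}}\label{sec:conclude}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Let $Y$ be a $J$-sketch. We show that $Y$ carries information about every bit of the uniform message $x$, where $\omega_m=(x,p)$.

Fix $i$ and let $\sigma:=(-1)^{x[i]}$. The length $M'$ is fixed, so we may fix the coins of the $i$th decoder so that it still succeeds with probability at least $\frac12+\gamma$, on average over $x$ and the deletion pattern. This means that $\E[\sigma\cdot\one[\text{it outputs }0]]\ge\gamma$. Let $T$ be a set of $K$ positions that contains $0$ and all of its queries that are in range. Let $\psi:\Gamma^K\to\{0,1\}$ indicate that the marker at position $0$ is $1$ and the decoder outputs $0$.

In the cyclic experiment, that marker is $1$ exactly when $0\le P<M_0$. Conditioned on this event, the experiment is the real deletion pattern. Hence, in the cyclic experiment,
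\[
\E[\sigma\psi]\ge\gamma M_0/M\ge\eps\gamma/4=2\delta_J .
\]
Since $8K^4/R\le\delta_J/4$, Lemma~\ref{lem:simulate} gives a fixed $f\in\cF_m$ of order $J$ with $\E[\sigma\langle f(\omega_m),\psi\rangle]\ge\frac74\delta_J$, after reordering the coordinates of $\psi$. The sign $\sigma$ is $\cG_m$-measurable. So Lemmas~\ref{lem:unroll} and~\ref{lem:norm}(a) give
\[
\E[\sigma\langle\phi(Y),\psi\rangle]\ge\delta_J .
\]
As $\langle\phi(Y),\psi\rangle\in[0,1]$, the law of $Y$ given either value of $x[i]$ is at distance at least $\delta_J$ from the law of $Y$. By Pinsker's inequality, $I(x[i];Y)\ge\delta_J^2$. The bits of $x$ are independent, so
\[
n\delta_J^2\le\sum_iI(x[i];Y)\le\Ent(Y)\le H_J,\qquad\text{and thus}\qquad n\le RH_J .
\]

By \eqref{eq:params}, $H_0\le R$ and $H_{j+1}=R^5H_j\sqrt{L_j}$. Using $L_j\le RH_j$ gives $R^{11}H_{j+1}\le(R^{11}H_j)^{3/2}$, and so $n\le R^{12(3/2)^J}\le R^{12K^\alpha}$. Using $L_j\le m$ gives $n\le R^2(R^5\sqrt m)^J$. Since $R\le Q^{O(1)}$ and $m\le\log M+2$, both bounds follow.
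\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:lower} and~\ref{thm:tight}]
For a non-adaptive decoder, $Q=O(k)$. The first bound of Theorem~\ref{thm:quant} gives $\log n=O(k^\alpha\log(k+1))$, and the second gives $\log n=O(\log^2(k+\log(2M)))$. These are the two non-adaptive claims.

An adaptive decoder can be made non-adaptive as in~\cite{KT00}. Guess its $k$ answers uniformly and make the queries that they lead to. Return its output if all the guesses were right, and a random bit otherwise. This replaces $\gamma$ by $\gamma|\Sigma|^{-k}$, so now $\log Q=O(k)$. The first bound gives $\log n=O(k^{1+\alpha})$, and $1+\alpha=\log3$. The second gives
\[
\log n\le c\log(k+1)\big(O(k)+\log\log(2M)\big).
\]
If $k<\log n$ and $\log M\le n^{c'/\log\log n}$ with $c'$ small, the term involving $M$ is at most $\frac12\log n$. Hence $k\log(k+1)=\Omega(\log n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lcc}]
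We use the reduction from~\cite{BCGLZZ21}, adapted to deletions. Two codewords of an LCC differ in more than $\eps M$ positions. Otherwise, deleting those positions would give the same word from both, and a symbol where they differ could not be corrected.

Represent a codeword $v$ by the set of pairs $(p,v[p])$, inside a ground set of size $M|\Sigma|$. Any two of these $2^n$ sets differ on at least a fraction $\theta:=\eps/|\Sigma|$ of the ground set. Haussler's packing theorem~\cite{Hau95} states that such a family of VC dimension $D$ has at most $e(D+1)(2e/\theta)^D$ members. So $D=\Omega(n)$.

Take shattered pairs $(p_1,a_1),\ldots,(p_D,a_D)$. Encode $x\in\{0,1\}^D$ by a codeword $v$ with $\one[v[p_i]=a_i]=x[i]$ for all $i$. Correcting position $p_i$ decodes $x[i]$. This gives a $(k,\eps,\gamma)$ deletion LDC of length $M$ with $\Omega(n)$ message bits, which is non-adaptive if the LCC is.
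\end{proof}

\section{Non-Adaptive LDCs with Subpolynomial Query Complexity}\label{sec:upper}

In this section we prove Theorem~\ref{thm:upper}. Fix $d\ge2$ and $s\ge1$, and set
\[
r:=d^2,\qquad q:=(d+3)(r+1),\qquad B:=4dq,\qquad N:=B^{d+2}.
\]
Then $B\ge200$ and $N=d^{O(d)}$. Let $\F$ be a prime field with $r<|\F|\le2r$.

\subsection{An Outer Code That Tolerates Distortion}

Let $V:=\{0,\ldots,d-1\}^d$. For $v\in V$, the Lagrange polynomial of $v$ on the grid $V\subseteq\F^d$ has degree at most $r$. Homogenizing it gives a form $P_v$ of degree $r$ in $d+1$ variables with $P_v(1,u)=\one[u=v]$ for all $u\in V$. For any $X\in\Z^{d+1}$, the coefficient of $i^r$ in $P_v(X+i(1,u))$ is $P_v(1,u)$. Therefore
\begin{equation}\label{eq:diff}
\sum_{i=0}^r(-1)^{r-i}\binom ri\,P_v\big(X+i(1,u)\big)=r!\cdot\one[u=v],
\end{equation}
and $r!\ne0$ in $\F$.

For an integer $p\ge0$ and $1\le\ell\le d$, let $X_\ell(p)\in\Z^{d+1}$ list the base-$B$ digits of $p$ in the places $BN^\ell,B^2N^\ell,\ldots,B^{d+1}N^\ell$. The digit in place $N^\ell$ is left unused, and will absorb errors. View a message of $n=s\,d^{d^2}$ bits as a function $x:V^d\to\{0,1\}^s\subseteq\F^s$. The outer code is
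\[
F_x(p):=\sum_{v_1,\ldots,v_d\in V}x(v_1,\ldots,v_d)\prod_{\ell=1}^dP_{v_\ell}(X_\ell(p))\ \in\F^s .
\]

To decode the entry at $u=(u_1,\ldots,u_d)\in V^d$, we use the steps and the set of offsets
\[
\Delta_\ell:=N^\ell\Big(1+B+\sum_{c=1}^du_\ell[c]\,B^{c+1}\Big),\qquad\cT_u:=\Big\{\sum_{\ell=1}^dj_\ell\Delta_\ell\ :\ 0\le j_\ell<q\Big\},
\]
where $u_\ell[1],\ldots,u_\ell[d]$ are the coordinates of $u_\ell$. We have $BN^\ell\le\Delta_\ell\le dB^{d+1}N^\ell=N^{\ell+1}/(4q)$, and so
\begin{equation}\label{eq:extent}
q(\Delta_1+\cdots+\Delta_\ell)\le N^{\ell+1}/2 .
\end{equation}
It follows that $\cT_u$ consists of $q^d$ points of $[0,N^{d+1}/2]$, any two of which are at least $(B-1)N\ge100N$ apart.

\begin{lemma}\label{lem:outer}
Suppose we are given pairs $(p_\tau,F_x(p_\tau))$ for $\tau\in\cT_u$, where
\begin{equation}\label{eq:distort}
\big|(p_{\tau'}-p_\tau)-(\tau'-\tau)\big|\le|\tau'-\tau|/N\qquad\text{for all }\tau,\tau'\in\cT_u .
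\end{equation}
Then we can compute $x(u)$.
\end{lemma}

\begin{proof}
For $0\le\ell\le d$ let
\[
F^{(\ell)}(p):=\sum_{v_{\ell+1},\ldots,v_d}x(u_1,\ldots,u_\ell,v_{\ell+1},\ldots,v_d)\prod_{\ell'>\ell}P_{v_{\ell'}}(X_{\ell'}(p)).
\]
Thus $F^{(0)}=F_x$, and $F^{(d)}$ is the constant $x(u)$. An \emph{$\ell$-cluster} is a subset of $\cT_u$ obtained by fixing $j_{\ell+1},\ldots,j_d$. We show by induction on $\ell$ that in each $\ell$-cluster we can find some $\tau$ and compute $F^{(\ell)}(p_\tau)$. The case $\ell=0$ is given, and the case $\ell=d$ is the lemma.

An $\ell$-cluster consists of $q$ many $(\ell-1)$-clusters, indexed by $j=j_\ell$. Let $\tau_0,\ldots,\tau_{q-1}$ be the points found in them, and write $p_j:=p_{\tau_j}$. By \eqref{eq:extent}, $\tau_{j+1}-\tau_j=\Delta_\ell\pm N^\ell/2$ and $|\tau_{j+1}-\tau_j|\le N^{\ell+1}/2$. So \eqref{eq:distort} gives $p_{j+1}-p_j=\Delta_\ell\pm N^\ell$. In other words,
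\[
p_{j+1}=p_j+e_j+BN^\ell\Big(1+\sum_{c=1}^du_\ell[c]\,B^c\Big)\qquad\text{with }0\le e_j\le2N^\ell .
\]

Perform these $q-1$ additions while writing each number $p$ as a low part $p\bmod BN^\ell$, the $d+1$ digits $X_\ell(p)$, and a high part $\lfloor p/N^{\ell+1}\rfloor$. The low part gains at most $2qN^\ell<BN^\ell$ in total, so it overflows at most once. Each digit gains at most $d$ per addition, including any incoming carry. Since $dq<B$, each digit also overflows at most once. So at most $d+2$ of the additions involve an overflow.

Since $q-1=(d+3)r+(d+2)$, some $r$ consecutive additions have no overflow. We know the $p_j$, so we can find such a run $p_j,\ldots,p_{j+r}$. Along it the high part is constant, and hence so is $X_{\ell'}$ for every $\ell'>\ell$. Also $X_\ell(p_{j+i})=X_\ell(p_j)+i(1,u_\ell)$. By \eqref{eq:diff},
\[
\sum_{i=0}^r(-1)^{r-i}\binom ri\,F^{(\ell-1)}(p_{j+i})=r!\cdot F^{(\ell)}(p_j).\qedhere
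\]
\end{proof}

\subsection{Useful Lemmas}

The first lemma is a standard inner code that can be read without knowing where its blocks begin.

\begin{lemma}\label{lem:inner}
For every $b\ge1$ and $w:=100b$, there is a map $E:\{0,1\}^b\to\{0,1\}^w$ with the following property. Let $Z$ be a substring of a concatenation of blocks $E(a_1)E(a_2)\cdots$. From any string $W$ of length $4w$ within edit distance $w/100$ of $Z$, we can compute the value $a_i$ of some block that overlaps $Z$.
\end{lemma}

\begin{proof}
Choose $E$ uniformly at random. The number of strings of length $w$ within edit distance $w/50$ of a given string is at most $\big(\sum_{i\le w/50}\binom{2w}{i}\big)^22^{w/50}\le2^{w/2}$. Since $2^{4b}(3w+1)^22^{-w/2}<1$, a union bound gives an $E$ with the following property. Whenever $a\notin\{a',a'',a'''\}$, the string $E(a)$ is at distance more than $w/50$ from every substring of $E(a')E(a'')E(a''')$.

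Given $W$, output any $a$ such that $E(a)$ is within $w/100$ of a substring of $W$. There is one, because $Z$ contains a whole block. For any such $a$, the string $E(a)$ is within $w/50$ of a substring of $Z$. That substring has length at most $1.02w$, so it overlaps at most three blocks, and $a$ must be the value of one of them.
\end{proof}

The second lemma says that a nonnegative function of bounded mean is evenly spread at most scales.

\begin{lemma}\label{lem:diff}
Let $g\ge0$ be a function of mean at most $1$ on a finite set. Let $g_0,\ldots,g_L$ be its averages over the cells of successively coarser partitions. For a uniform point and a uniform $\lambda\in\{0,\ldots,L-1\}$,
\[
\E\left[\frac{|g_\lambda-g_{\lambda+1}|}{1+g_{\lambda+1}}\right]\le\sqrt{2/L}.
\]
\end{lemma}

\begin{proof}
For $a,b\ge0$ we have
\[
\frac{(a-b)^2}{(1+a)(1+b)^2}=\frac1{1+a}-\frac1{1+b}+\frac{a-b}{(1+b)^2}.
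\]
Take $a=g_\lambda$ and $b=g_{\lambda+1}$. The last term has mean zero, and the other two terms telescope over $\lambda$. So the left side has expectation at most $1/L$. The lemma follows from the Cauchy--Schwarz inequality, because $\E[1+g_\lambda]\le2$.
\end{proof}

\subsection{The Code and Its Decoder}

Let $\zeta:=1/(8N)$, and let $\cA$ be the set of multiples of $\zeta$ in $[\frac12,\frac32]$. These are our guesses for the slope. Set
\[
K:=|\cA|\,q^d,\qquad L:=(240K^2/\zeta)^2,\qquad R:=2N^{d+1}.
\]

\paragraph{Encoding.}
For $0\le\beta<8R^L$, form the \emph{record}
\[
\Big(\beta,\ F_x(\lfloor\beta/4\rfloor),\ F_x(\lfloor\beta/(4R)\rfloor),\ \ldots,\ F_x(\lfloor\beta/(4R^{L-1})\rfloor)\Big).
\]
It takes $b=O(L(\log R+s\log d))$ bits. The codeword $\C(x)$ is the concatenation of the records in order, each encoded by Lemma~\ref{lem:inner}. Its length is $M=8wR^L$.

Let $\Lambda_\lambda:=4wR^\lambda$. The received word $y$ has at least $M/2=\Lambda_L$ symbols. For each $0\le\lambda\le L$, cut its first $\Lambda_L$ positions into \emph{$\lambda$-cells} of length $\Lambda_\lambda$. We call the $0$-cells \emph{windows}.

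\paragraph{Decoding $x(u)$.}
\begin{enumerate}
\item Choose $\lambda\in\{0,\ldots,L-1\}$ uniformly. Choose a uniform $(\lambda+1)$-cell, called the \emph{frame}, and number its $\lambda$-cells $0,\ldots,R-1$. Choose $c_0\in\{0,\ldots,R/2-1\}$ uniformly.
\item For each $a\in\cA$ and $\tau\in\cT_u$, \emph{probe} the cell numbered $c_0+\lfloor\tau/a\rfloor$, which is less than $R$. To probe a cell, read $O(\log K)$ independent uniform windows inside it.
\item Decode each window by Lemma~\ref{lem:inner}. From the resulting record, extract the number $p=\lfloor\beta/(4R^\lambda)\rfloor$ and the entry that claims to be $F_x(p)$. The result of a probe is its most frequent pair.
\item Find an $a\in\cA$ whose probes satisfy \eqref{eq:distort}, and apply Lemma~\ref{lem:outer} to them. If this fails, output $0$.
\end{enumerate}

The positions read depend only on $u$ and the decoder's coins, so the decoder is non-adaptive.

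\subsection{Concluding Theorem~\ref{thm:upper}}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Both $K$ and $L$ are $d^{O(d)}$, and $w\le s\,d^{O(d)}$. So the decoder makes $O(wK\log K)\le s\,d^{O(d)}$ queries, and $M\le s\,2^{d^{O(d)}}$. For the last statement of the theorem, take $s=1$ and the least $d$ with $d^{d^2}\ge n$, and pad the message with zeros. Then $d\log d=O(\sqrt{\log n\log\log n})$. It remains to prove correctness.

\paragraph{The alignment.}
Fix an alignment of $y$ with $\C(x)$ that uses at most $\eps_0M$ insertions and deletions. If position $t$ of $y$ was inserted, let $\iota(t):=1$ and $\kappa(t):=0$. Otherwise let $\iota(t):=0$, and let $\kappa(t)$ be the number of consecutive deleted symbols just before the partner of $t$ in $\C(x)$. Define
\[
\varphi(t):=\sum_{t'<t}\big(1-\iota(t')+\kappa(t')\big).
\]
The substrings $y[t,t')$ and $\C(x)[\varphi(t),\varphi(t'))$ are within edit distance equal to the sum of $\iota+\kappa$ over $[t,t')$. The mean of $\iota+\kappa$ on $[0,\Lambda_L)$ is at most $2\eps_0$.

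\paragraph{The errors are evenly spread.}
Let $\bar\iota,\bar\kappa$ be the averages of $\iota,\kappa$ over the frame, and let $\iota_c,\kappa_c$ be their averages over cell $c$. Put $D(c):=|\iota_c-\bar\iota|+|\kappa_c-\bar\kappa|$. By Markov's inequality, the event $\mathcal E$ that $\bar\iota+\bar\kappa\le40\eps_0$ has probability at least $0.95$. Applying Lemma~\ref{lem:diff} to $\iota$ and to $\kappa$ gives
\[
\E\Big[\one_{\mathcal E}\cdot\frac1R\sum_{c=0}^{R-1}D(c)\Big]\le4\sqrt{2/L}\le6/\sqrt L .
\]
Consider the sets of cells $\{c_0+\lfloor\tau/a\rfloor\}$ and $[c_0+\lfloor\tau/a\rfloor,\,c_0+\lfloor\tau'/a\rfloor)$, for $a\in\cA$ and $\tau<\tau'$ in $\cT_u$. There are at most $K^2$ of them. Each is a fixed set translated by $c_0$, which is uniform over $R/2$ values. So $\one_{\mathcal E}$ times the average of $D$ on such a set has expectation at most $12/\sqrt L$. By Markov's inequality and a union bound, with probability at least $0.95-12K^2/(\zeta\sqrt L)=0.9$,
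\begin{equation}\label{eq:even}
\mathcal E\text{ holds, and $D$ has average at most $\zeta$ on every one of these sets.}
\end{equation}
Assume \eqref{eq:even} from now on.

\paragraph{Every probe returns a true pair.}
Let $c$ be a probed cell, starting at position $t_c$. The average of $\iota+\kappa$ on it is at most $40\eps_0+\zeta\le10^{-4}$. Call a window \emph{good} if $\iota+\kappa$ sums to at most $w/100$ on it. At least $96\%$ of the windows in the cell are good. By Hoeffding's inequality, with probability at least $0.95$, at least $80\%$ of the sampled windows are good in every probe. Assume this as well.

By Lemma~\ref{lem:inner}, a good window yields the record of a block $\beta$ with
\[
\varphi(t_c)-w<\beta w<\varphi(t_c)+(1+10^{-4})\Lambda_\lambda .
\]
So it yields a true pair $(p,F_x(p))$, and $p=\lfloor\beta w/\Lambda_\lambda\rfloor$ takes one of at most three values, each equal to $\varphi(t_c)/\Lambda_\lambda\pm2$. Since $0.8/3>0.2$, the most frequent pair in the probe comes from a good window. Thus every probe returns a true pair, and by Lemma~\ref{lem:outer} any $a$ that passes the test in step 4 gives the right answer.

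\paragraph{Some slope passes the test.}
Choose $a\in\cA$ within $\zeta$ of $1-\bar\iota+\bar\kappa$. Let $\tau<\tau'$ be in $\cT_u$, and let $c<c'$ be the cells probed for them. Then $c'-c=(\tau'-\tau)/a\pm1$. By \eqref{eq:even},
\[
\frac{\varphi(t_{c'})-\varphi(t_c)}{\Lambda_\lambda}=(c'-c)(a\pm2\zeta).
\]
Since $\frac12\le a\le\frac32$, the numbers returned by the two probes satisfy
\[
p_{\tau'}-p_\tau=(\tau'-\tau)(1\pm4\zeta)\pm6 .
\]
Here $4\zeta=1/(2N)$, and $6\le(\tau'-\tau)/(2N)$ because $\tau'-\tau\ge100N$. So \eqref{eq:distort} holds for this $a$. The decoder therefore outputs $x(u)$ with probability at least $0.85$.
\end{proof}

\end{document}
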